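\documentclass[12pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb,enumerate}
\usepackage[T1]{fontenc}

\newcommand{\IR}{\mathbb R}
\newcommand{\IT}{\mathbb T}
\newcommand{\IP}{\mathbb P}
\newcommand{\IE}{\mathbb E}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\jb}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Assumption}[Theorem]{Assumption}

\begin{document}
\title{The Vlasov-Poisson-Landau dynamics as a limit of Newtonian extended charges}
\author{Claude}
\date{Autonomous unpublished manuscript}
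\maketitle

\begin{abstract}
\noindent We derive the nonlinear, spatially inhomogeneous Vlasov-Poisson-Landau equation from Newton's equations for $N$ identical particles on the three-dimensional torus. The pair potential is that of two extended charges of radius $N^{-\delta}$, $\delta<\frac1{10}$. Where the charges overlap, it is modified by a smooth, rapidly oscillating function which can be taken smaller than any prescribed power of $1/N$. The dynamics are deterministic and reversible, and only the initial data are random. Molecular chaos propagates for as long as the limiting solution is regular. In particular, a uniformly small change of the potential can turn the mean field limit into an irreversible equation.
\end{abstract}

\section{Introduction}
The standard kinetic model of a collisional plasma is the Vlasov-Poisson-Landau equation
\begin{equation}\label{VPL}
\partial_t f+p\cdot\nabla_q f+(k*\rho_t)\cdot\nabla_p f=\nu\,Q(f),\qquad \rho_t(q)=\int f(t,q,p)\,\dd p .
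\end{equation}
Here $q\in\IT^3=\IR^3/\mathbb Z^3$, $p\in\IR^3$ and $\nu>0$. The periodic Coulomb kernel is $k=-\nabla\Phi$, where $-\Delta\Phi=4\pi\sigma(\delta_0-1)$ and $\sigma=\pm1$. Landau's collision operator is
\begin{equation}\label{Landau}
Q(f)=\nabla_p\cdot\int a(p-p_*)\bigl[f(q,p_*)\nabla_pf(q,p)-f(q,p)\nabla_pf(q,p_*)\bigr]\,\dd p_*,
\end{equation}
with $a(w)=|w|^{-1}(\mathrm{Id}-w\otimes w/|w|^2)$. Our question is whether \eqref{VPL} can be obtained from classical particles with a pair interaction.\\

\noindent\textbf{The collisionless equation.} For $\nu=0$ this is the problem of the mean field limit, solved for Lipschitz forces in \cite{BraunHepp,Dobrushin}. Lazarovici \cite{Lazarovici} obtained the Vlasov-Poisson equation in $\IR^3$ from extended charges of radius $N^{-\delta}$, $\delta<\frac1{15}$. Smaller cut-offs were reached by Lazarovici and Pickl \cite{LP} ($\delta<\frac13$) and by Feistl-Held and Pickl \cite{FHP} ($\delta<\frac5{12}$). The cut-off has recently been removed by Duerinckx and Jabin \cite{DJ} in two dimensions, and by He and Lin \cite{HL1,HL2} in three dimensions for short times.\\

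\noindent\textbf{The collision term.} Much less is known for $\nu>0$, where an irreversible equation has to emerge from reversible dynamics. Bobylev, Pulvirenti and Saffirio \cite{BPS} proved a consistency result for the Landau equation in the weak coupling limit. Duerinckx and Saint-Raymond \cite{DSR} identified a collisional correction to the mean field limit, on time scales on which it is still small. Linear Landau equations have been derived for a single particle in a random medium or in a free gas \cite{KP,DGL,DR,BLB}. The nonlinear, spatially homogeneous equation has been obtained from \emph{stochastic} particle systems of Kac type, see \cite{MPS,Tabary,FW}. For hard spheres without a self-consistent field, Deng, Hani and Ma \cite{DHM} derived the Boltzmann equation on the lifespan of a regular solution. We know of no derivation of \eqref{VPL} from deterministic dynamics.\\

\noindent\textbf{The present result, open problems.} We start from the extended charges of \cite{Lazarovici} and add to their potential a smooth even function $W_N$, which vanishes unless the two charges overlap. For any $\gamma>0$ we can achieve $\|W_N\|_\infty\le N^{-\gamma}$, before the mean field factor $1/N$ is applied. The function $W_N$ is the same for all pairs and all initial data, and does not depend on time. We prove that the particle system converges to \eqref{VPL}, with no restriction on the time or on the size of the solution.

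The idea is to give the interior of the charges a fine corrugation, so that the relative position of each pair moves through a Lorentz gas of very weak obstacles. Although all pairs share the same obstacles, they typically never meet the same one twice. A frozen potential then acts like a noise which conserves energy and momentum.

The result has clear limits. The potential is constructed for this purpose. It is small, but its gradient is very large, and we do not quantify the scale on which it oscillates. We do not settle the classical weak coupling problem, in which one fixed radial potential is rescaled, nor the derivation of $Q$ from the Coulomb force alone. The mean field limit for point charges beyond the short times of \cite{HL1,HL2} also remains open.

\section{The microscopic model}
Fix $\nu>0$, $0<\delta<\frac1{10}$ and $\alpha\ge\alpha_0$, where $\alpha_0$ is a sufficiently large absolute constant. Set
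\[ r=r_N=N^{-\delta},\qquad \theta=N^{-\alpha}. \]
Throughout, $N$ is large, $\jb p=(1+|p|^2)^{1/2}$, and $c,C$ denote positive constants independent of $N$. In expressions of the form $N^C$, the exponent is absolute. In particular it does not depend on $\alpha$.

Let $\chi\in C_0^\infty(\IR^3)$ be a radial probability density supported in the unit ball, and let $\chi^N=r^{-3}\chi(\cdot/r)$. As in \cite{Lazarovici}, two charges with this form factor interact through $\Phi^N=\chi^N*\chi^N*\Phi$. The force $k^N=-\nabla\Phi^N$ satisfies
\begin{equation}\label{kN}
|k^N(y)|\le C(r+|y|)^{-2},\qquad \|\nabla^jk^N\|_\infty\le C(j)\,r^{-2-j}.
\end{equation}
We write $z_i=(q_i,p_i)$ and $Z=(z_1,\dots,z_N)$. For a pair $e=(i,j)$, $i<j$, we put $y_e=q_i-q_j$ and $w_e=p_i-p_j$. The microscopic dynamics $Z(t)$ are generated by the Hamiltonian
\begin{equation}\label{Ham}
H=H_0+\frac1N\sum_eW_N(y_e),\qquad H_0=\sum_i\frac{|p_i|^2}2+\frac1N\sum_e\Phi^N(y_e).
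\end{equation}
The empirical measure is $\mu[Z]=\frac1N\sum_i\delta_{z_i}$.

\subsection{The corrugation}
Let $\omega(y)=\exp(1-\frac1{1-|y|^2})$ for $|y|<1$ and $\omega(y)=0$ otherwise. For $b\in\IR^2$ put $\mathcal I(b)=\int\nabla_b\,\omega(b,s)\,\dd s$, and define
\begin{equation}\label{lambda}
c_\omega=\int|\mathcal I(b)|^2\,\dd b,\qquad \lambda=\frac{4\nu}{c_\omega N\theta^2}.
\end{equation}
Given $0<\ell<r$, let $\cP\subset\IT^3$ be a Poisson point process with intensity $\frac{\lambda}{2\ell^2}\chi^N(x)\,\dd x$. Our potential will be one realization of
\begin{equation}\label{W}
W_N(y)=N\theta\sum_{x\in\cP}\Bigl[\omega\Bigl(\frac{y-x}\ell\Bigr)+\omega\Bigl(\frac{y+x}\ell\Bigr)\Bigr].
\end{equation}
It is smooth, even, and supported in $\{|y|\le2r\}$.

\subsection{The associated jump process}
In units of $\ell$, the passage of a pair through one obstacle is described, as $\ell\to0$, by
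\begin{equation}\label{scat}
\ddot y=-2\theta\,\nabla\omega(y),\qquad y(0)=n\in S^2,\quad \dot y(0)=w,\quad w\cdot n<0 .
\end{equation}
The potential is radial and repulsive. Thus, unless $n$ is parallel to $w$, the solution leaves the unit ball transversally, in finite time, with a velocity $w'$ such that $|w'|=|w|$. For $e=(i,j)$ and $w=w_e$, let $Z'$ be obtained from $Z$ by adding $\frac12(w'-w)$ to $p_i$ and subtracting it from $p_j$. Define
\[ J_eg(Z)=\lambda\int_{S^2}(w_e\cdot n)_-\bigl[g(Z')-g(Z)\bigr]\,\dd n . \]
With $\nabla_e=\nabla_{p_i}-\nabla_{p_j}$ we also set
\[ \cL_e=\nabla_e\cdot a(w_e)\nabla_e,\qquad \Gamma_e(g,h)=\nabla_eg\cdot a(w_e)\nabla_eh,\qquad \Gamma_e(g)=\Gamma_e(g,g). \]
Note that $\cL_e=4|w_e|^{-3}\Delta_{S^2}$, acting on the direction of $w_e$. Both $J_e$ and $\cL_e$ commute with multiplication by functions of $|w_e|$.

\begin{Lemma}\label{Lemma:scat}
\begin{enumerate}[i)]
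\item Under $(w\cdot n)_-\dd n$, the direction of $w'$ has a density on $S^2$, which depends only on $|w|$ and on the angle $\vartheta$ between $w$ and $w'$. In particular, the kernel of $J_e$ is symmetric with respect to Lebesgue measure.
\item $|w'-w|\le C\min\{|w|,\theta/|w|\}\le C\sqrt\theta$.
\item For $r\le|w_e|\le2N^2$,
\[ \Bigl|J_eg-\frac\nu N\cL_eg\Bigr|\le N^C\bigl(\theta\|g\|_{C^2}+\theta^2\|g\|_{C^4}\bigr). \]
The norms refer to $g$ as a function of $w'$ on the spherical cap $|w'|=|w_e|$, $|w'-w_e|\le C\theta/r$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $b$ be the projection of $n$ on $w^\perp$, so that $(w\cdot n)_-\dd n=|w|\,\dd b$ on the unit disc. We have
\[ \vartheta=\pi-2\int_{s_*}^\infty\frac{|b|\,\dd s}{s^2\sqrt{1-|b|^2/s^2-4\theta\omega(s)/|w|^2}}, \]
where $s_*\in(0,1)$ is the unique zero of the radicand. This zero is simple, and $\omega$ is analytic near it. Splitting the integral at a fixed point slightly above $s_*$ shows that $\vartheta$ is analytic in $|b|\in(0,1)$. It is positive and tends to $0$ as $|b|\to1$, so its critical points are isolated. Since the azimuth of $b$ is uniform, i) follows.

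After rescaling time, \eqref{scat} depends smoothly on the single parameter $\theta/|w|^2$. Hence, uniformly in $b$,
\begin{equation}\label{angle}
\vartheta=2\theta|w|^{-2}|\mathcal I(b)|+O(\theta^2|w|^{-4}).
\end{equation}
Together with $\vartheta\le\pi$, this gives ii). The mean of $g$ over a circle of angular radius $\vartheta$ is $g+\frac14\vartheta^2\Delta_{S^2}g$, up to $C\vartheta^4$ times the angular $C^4$ norm. By \eqref{angle}, the leading term of $J_eg$ is therefore $\lambda\theta^2c_\omega|w|^{-3}\Delta_{S^2}g=\frac\nu N\cL_eg$, and the two remainders are bounded as in iii).
\end{proof}

Let $\bar Z(t)$ be the Markov process which follows the flow of $H_0$ and jumps according to $\sum_e\chi^N(y_e)J_e$. We write $\bar\IP$ and $\bar\IE$ for its law and expectation. It conserves $H_0$, so its rates are bounded along each path. If it starts in
\[ \cB=\{Z:\ \max_i|p_i|\le N\}, \]
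it stays in a compact invariant set on which $\max_i|p_i|\le N^2$. This process is only a tool for the proof.

\subsection{Regular solutions}
\begin{Assumption}\label{Ass}
The function $f>0$ is a classical solution of \eqref{VPL} on $[0,T^*)$, $T^*\le\infty$, of total mass one. For each $T<T^*$ there are constants $c_0,C_0,C_1,\ldots>0$ such that, on $[0,T]$,
\[ f\le C_0e^{-c_0|p|},\qquad |\nabla_{q,p}^j\log f|\le C_j\quad(j\ge1). \]
\end{Assumption}

These bounds imply a positive lower bound for $f$ on compact sets. For the existence theory of \eqref{VPL} we refer to \cite{Guo,CDL}. Gaussian tails are not admitted. For data with exponential tails, however, the assumption requires nothing beyond smoothness of the solution.

\begin{Lemma}\label{Lemma:reg}
Let $f\ge0$ be a smooth solution of mass one on $[0,T]$, with $|\nabla_{q,p}^jf|\le C(j)\jb p^{-4}$ for all $j\ge0$. Suppose that $f_0=e^{-\jb p}h_0$ with $h_0\in C_b^\infty$ and $\inf h_0>0$. Then the bounds of Assumption \ref{Ass} hold on $[0,T]$.
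\end{Lemma}
\begin{proof}
Since $Q(f)=(a*_pf):\nabla_p^2f+8\pi f^2$, we may regard \eqref{VPL} as a linear degenerate parabolic equation. In the variables $(q-tp,p)$ its coefficients are bounded together with all their derivatives. This remains true after conjugation with $e^{-\jb p}$. Such an equation has, for data in $C_b^\infty$, a solution $h$ with bounded derivatives of all orders (Ole\u{\i}nik's theorem, see \cite[Sec.~3.2]{SV}). Take the datum $h_0$. The maximum principle gives $\inf h>0$. It also gives $f=e^{-\jb p}h$, because both sides are bounded solutions of the same linear problem.
\end{proof}

\section{Statement of the results}
\begin{Definition}
For probability measures on $\IT^3\times\IR^3$ let
\[ d_{BL}(\mu,\mu')=\sup\Bigl\{\int\varphi\,\dd(\mu-\mu'):\ \|\varphi\|_\infty\le1,\ \|\varphi\|_{Lip}\le1\Bigr\}. \]
For a path $Z(\cdot)$ we abbreviate $d_T(Z,f)=\sup_{0\le t\le T}d_{BL}(\mu[Z(t)],f_t)$. A path of the jump process is \emph{gap-free} on $[0,T]$ if each particle takes part in a jump during every open subinterval of length $r^2$.
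\end{Definition}

\begin{Proposition}[Stochastic Result]\label{Prop:jump}
Let $f$ satisfy Assumption \ref{Ass}, let $T<T^*$, and let $\bar Z(0)$ have law $f_0^{\otimes N}$. For $N\ge N_0$,
\[ \bar\IP\bigl[\bar Z(0)\in\cB,\ \bar Z\text{ is gap-free on }[0,T],\ d_T(\bar Z,f)\le4r\bigr]\ge1-e^{-4Nr^4}. \]
The threshold $N_0$ depends on $f$ only through $T,c_0,C_0,\dots,C_{n_0+4}$, where $n_0$ is a fixed integer with $\delta(10+60/n_0)<1$.
\end{Proposition}

\begin{Proposition}[Comparison Result]\label{Prop:comp}
For each large $N$, all sufficiently small $\ell=\ell_N$ have the following property. Let $Z(0)$ and $\bar Z(0)$ have the same density, bounded by $e^{N^2}$, and let $Z(0)$ be independent of $\cP$. Then, for every $T\in\{\frac1N,\frac2N,\dots,N\}$ and every continuous curve $(f_t)_{t\le T}$ of probability measures,
\begin{multline*}
\IP\bigl[d_T(Z,f)\le5r\bigr]\\
\ge\bar\IP\bigl[\bar Z(0)\in\cB,\ \bar Z\text{ is gap-free on }[0,T],\ d_T(\bar Z,f)\le4r\bigr]-e^{-N}.
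\end{multline*}
Moreover, $\IP[\|W_N\|_\infty>6N\theta]\le e^{-N}$.
\end{Proposition}

\begin{Theorem}[Main Result]\label{Thm}
Let $\nu>0$, $\sigma=\pm1$, $0<\delta<\frac1{10}$ and $\gamma>0$. There exist even functions $W_N\in C^\infty(\IT^3)$ with
\[ \operatorname{supp}W_N\subset\{|y|\le2r_N\},\qquad \|W_N\|_\infty\le N^{-\gamma}, \]
such that the following holds. For every solution $f$ of \eqref{VPL} satisfying Assumption \ref{Ass} and every $T<T^*$, there is $c>0$ such that the flow of \eqref{Ham} satisfies
\[ \IP_0\Bigl[\sup_{0\le t\le T}d_{BL}\bigl(\mu[Z(t)],f_t\bigr)>15\,r_N\Bigr]\le e^{-cN^\delta} \]
for all large $N$. Here $\IP_0=f_0^{\otimes N}$ is the law of $Z(0)$.
\end{Theorem}

\begin{Remark}\mbox{}
\begin{enumerate}
\item By exchangeability, every fixed marginal of the law of $Z(t)$ converges weakly to the corresponding tensor power of $f_t$.
\item Almost every realization of the sequence \eqref{W} has the stated properties, after discarding finitely many $N$.
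\item The coefficient $\nu$ is arbitrary. Pair potentials which agree up to $O(N^{-\gamma})$ can thus have different kinetic limits. There is no conflict with \cite{Lazarovici}, whose estimates concern the forces.
\item Each particle undergoes at least of the order of $N^{2\alpha}$ deflections per unit time, so the regime is far from that of a dilute gas.
\end{enumerate}
\end{Remark}

\subsection{Sketch of the Proof}
\begin{enumerate}
\item We compare the law of $\bar Z(t)$ with $f_t^{\otimes N}$ in $L^2$, at the price of a weight $\exp(-\int U_+)$. We then bound $U$ by a coarse-grained relative entropy and apply Gronwall's lemma along each path. This is a variant of the relative entropy method of Yau \cite{Yau} and Jabin and Wang \cite{JW}. Stochastic collisions between nearby particles were used for the Boltzmann equation by Rezakhanlou \cite{Rez}.
\item The constants in this argument involve the singular kernel $\chi^N(y)/|w|$. Cutting it at $|w|=r$ leads to a critical inequality, which closes thanks to a logarithm in the entropy.
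\item For $|w|<r$ an unbounded term $r^2\chi^N(y)/|w|$ remains. We absorb it with a Hardy inequality, using the collisions of the two particles with third ones.
\item We pass from Newton's equations to the jump process by Gallavotti's argument for the Lorentz gas \cite{Gal}. Desvillettes and Ricci \cite{DR} used that argument to derive a linear Landau equation. The new point is that $\binom N2$ coupled curves share the obstacles. We show that frequent jumps exclude recollisions.
\item The probability estimates are strong enough to fix one realization of the potential for all solutions at once.
\end{enumerate}

\section{A Gronwall-type Argument}
In this section $f$ and $T$ are fixed, $t\in[0,T]$, and all configurations satisfy $\max_i|p_i|\le N^2$. We write $G=f_t^{\otimes N}$, $\psi=\nabla_p\log f$, $E=k*\rho_t$ and $\mu=\mu[Z]$. For two points $z,z_*$ we put $y=q-q_*$ and $w=p-p_*$. We fix a smooth radial function $0\le\beta\le1$ on $\IR^3$ which equals $1$ on the unit ball and vanishes outside the ball of radius $2$.

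\subsection{A weighted $L^2$ estimate}
By \eqref{VPL}, the derivative of $\log G$ along the flow of $H_0$ is
\begin{equation}\label{Psi}
\Psi=\sum_i\Bigl[\nu\frac{Q(f)}f-E\cdot\psi\Bigr](z_i)+\frac1N\sum_{i,j}k^N(q_i-q_j)\cdot\psi(z_i).
\end{equation}
For $e=(i,j)$ let $L_e=\log f(z_i)+\log f(z_j)$. Given locally bounded measurable functions $Y_e(t,Z)$, to be chosen below, define
\begin{align}
u_e&=\lambda\int_{S^2}(w_e\cdot n)_-\Bigl[\cosh\Bigl(\frac{L_e(Z')-L_e(Z)}2\Bigr)e^{Y_e(Z')-Y_e(Z)}-1\Bigr]\dd n,\label{ue}\\
U&=\sum_e\chi^N(y_e)u_e-\frac\Psi2,\qquad I_t=\int_0^tU_+(s,\bar Z(s))\,\dd s.\notag
\end{align}

\begin{Lemma}\label{Lemma:L2}
For every measurable $X\ge0$,
\[ \bar\IE\bigl[\one_{\bar Z(0)\in\cB}\,e^{-I_t}X(\bar Z(t))\bigr]\le\Bigl(\int X^2G\Bigr)^{1/2}. \]
\end{Lemma}
\begin{proof}
The left side is $\int XF_t$, where $F_0=\one_\cB f_0^{\otimes N}$ and the derivative of $F$ along the flow of $H_0$ is $\sum_e\chi^N(y_e)J_eF-U_+F$. All this takes place on a compact invariant set. There the rates, $U$ and $\log G$ are bounded, so $F$ is bounded and Lipschitz along the flow.

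Put $g=F/\sqrt G$. Denote by $\iint_e$ the integral against $\lambda\chi^N(y_e)(w_e\cdot n)_-\,\dd n\,\dd Z$, which is symmetric in $(Z,Z')$, and use primes for values at $Z'$. By Liouville's theorem and symmetry,
\begin{align*}
\frac12\frac{\dd}{\dd t}\int g^2&=\sum_e\iint_e\bigl(gg'e^{(L_e'-L_e)/2}-g^2\bigr)-\int\Bigl(U_++\frac\Psi2\Bigr)g^2\\
&=\sum_e\iint_e\Bigl(gg'\cosh\frac{L_e'-L_e}2-g^2\Bigr)-\int\Bigl(U_++\frac\Psi2\Bigr)g^2 .
\end{align*}
Insert $2gg'\le g^2e^{Y_e'-Y_e}+(g')^2e^{Y_e-Y_e'}$ and use symmetry again. The right side is then at most $\int(U-U_+)g^2\le0$. Thus $\int g^2\le1$, and the claim follows from the Cauchy-Schwarz inequality.
\end{proof}

\subsection{A coarse-grained entropy}
Let $\Lambda=\IT^3\times[-\log^2N,\log^2N]^3$. Let $\cF$ be the class of measurable functions $\varphi$ such that
\[ |\nabla^j\varphi|\le r^{-6-j}\ \text{ on }\Lambda\quad(0\le j\le n_0),\qquad \varphi\le\tfrac{c_0}2|p|\ \text{ outside }\Lambda. \]
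We use the theorem of Kolmogorov and Tikhomirov \cite{KT}: the unit ball of $C^{n_0}([0,1]^6)$ can be covered by $\exp(C\epsilon^{-6/n_0})$ balls of radius $\epsilon$ in the supremum norm.

\begin{Lemma}\label{Lemma:D}
There is a measurable function $D=D(t,Z)\ge r^4$ such that $\int e^{ND}G\le e^{2Nr^4}$ and
\begin{equation}\label{ent}
\int\varphi\,\dd\mu\le D+\int(e^\varphi-1)f\qquad\text{for all }\varphi\in\cF .
\end{equation}
\end{Lemma}
\begin{proof}
Divide $\Lambda$ into boxes with sides comparable to $r$. On each of them apply the covering theorem, after rescaling, with $\epsilon=cr^{10}$. We obtain functions $\varphi_1,\dots,\varphi_M$ such that each $\varphi\in\cF$ satisfies $\varphi_l\le\varphi\le\varphi_l+r^4/2$ on $\Lambda$ for some $l$. By the choice of $n_0$,
\[ \log(M+1)\le Cr^{-6-60/n_0}\log^6N\le Nr^4. \]
Extend $\varphi_l$ by $c_0|p|/2$ outside $\Lambda$, and put
\[ D=r^4+\max\{0,X_1,\dots,X_M\},\qquad X_l=\int\varphi_l\,\dd\mu-\int(e^{\varphi_l}-1)f . \]
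Since $\int_{\Lambda^c}e^{c_0|p|/2}f\le r^4/2$, we have \eqref{ent}. Independence and $\log x\le x-1$ give $\int e^{NX_l}G\le1$, which proves the exponential bound.
\end{proof}

For $\varphi\in\cF$ with $\|\varphi\|_\infty\le C$, inequality \eqref{ent} implies
\begin{equation}\label{ent2}
\int\varphi\,\dd(\mu-f)\le D+C\int\varphi^2f .
\end{equation}
We call $(t,Z)$ \emph{good} if $D\le r^4\log N$. The kernels below will be dominated by the smooth symmetric function
\[ m(z,z_*)=\frac{r^{-3}\beta(y/r)}{(r^2+|w|^2)^{1/2}}+\frac1{r^2+\sum_{l=1}^3\sin^2(\pi y_l)} . \]
Uniformly in $z$, it satisfies
\begin{equation}\label{mb}
m\le Cr^{-4},\qquad\int mf(z_*)\,\dd z_*\le C,\qquad\int m^2f(z_*)\,\dd z_*\le Cr^{-3}.
\end{equation}

\begin{Lemma}\label{Lemma:good}
If $(t,Z)$ is good, then for all $z$:
\begin{enumerate}[i)]
\item $\int m(z,z_*)\,\dd\mu(z_*)\le C$.
\item $\int\chi^N(y)\jb{p_*}\,\dd\mu(z_*)\le C$.
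\item $\int\chi^N(y)\one_{|w|\ge1}\one_{|p_*|\le6}\,\dd\mu(z_*)\ge c$.
\item The function $h(z)=\int\chi^N(y)\jb{p_*}\beta(\frac w{3r})\,\dd\mu(z_*)$ satisfies $h\le C$ and $\int h\,\dd\mu\le Cr^3$.
\end{enumerate}
\end{Lemma}
\begin{proof}
i) Take $\varphi=cr^4(\log N)\,m(z,\cdot)\in\cF$, with $c$ so small that $e^\varphi\le r^{-1/2}$. By \eqref{mb},
\[ \int(e^\varphi-1)f\le\int\varphi f+r^{-1/2}\int\varphi^2f\le Cr^4\log N+Cr^{9/2}\log^2N . \]
Hence \eqref{ent} gives $\int\varphi\,\dd\mu\le Cr^4\log N$.

ii) Take $\varphi(z_*)=cr^3\chi^N(y)\jb{p_*}$, with $c\|\chi\|_\infty\le c_0/4$. Then $\varphi\in\cF$ and $\int(e^\varphi-1)f\le Cr^3$, while $D\le r^3$.

iii) Fix a vector $p_0$ of length $4$ and take $\varphi(z_*)=-r^3\chi^N(y)\beta(p_*\pm p_0)$. Then $\int(e^\varphi-1)f\le-cr^3$, while $D=o(r^3)$. For one of the two signs, the support of $\beta(\cdot\pm p_0)$ has distance at least $1$ from $p$.

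iv) By ii), $h\le C$. Integrating ii) in $q$ gives $\int\jb{p_*}\,\dd\mu\le C$. It follows that $h\in\cF$ and $\int hf\le Cr^3$. Now apply \eqref{ent} to $h$.
\end{proof}

\subsection{The bound on $U$}
Let
\[ \zeta(w)=1-\beta(w/r),\qquad \xi(w)=(|w|^2+\theta)^{1/2}\,\tilde\beta(w/r), \]
where $\tilde\beta$ is smooth, equals $1$ on the ball of radius $2$ and vanishes outside the ball of radius $3$. Then $|\nabla\xi|\le C$, and $|\nabla^2\xi|\le C/r$ for $|w|\ge2r$. For $|w|\le2r$ we have $\nabla^2\xi=\xi^{-1}(\mathrm{Id}-w\otimes w/\xi^2)$. Hence, for every orthogonal projection $\Pi$ of rank two,
\begin{equation}\label{hardy}
\Pi:\nabla^2\xi(w)\ge(|w|^2+\theta)^{-1/2},\qquad|w|\le2r .
\end{equation}
With a constant $K$ to be fixed, we choose
\begin{align*}
\Xi_i&=\frac{Kr^2}N\sum_{l\ne i}\chi^N(q_i-q_l)\,\jb{p_l}\,\xi(p_i-p_l),\\
Y_e&=\tfrac12\zeta(w_e)L_e-\one_{|w_e|\ge1}(\Xi_i+\Xi_j),\qquad e=(i,j).
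\end{align*}

\begin{Lemma}\label{Lemma:U}
For a suitable $K$, we have $U\le CND$ at good points, and $U\le N^C\theta^{-2}$ everywhere.
\end{Lemma}
\begin{proof}
By Lemma \ref{Lemma:scat} ii), a jump of the pair $e$ changes $L_e$ and $Y_e$ by at most $N^C\sqrt\theta\le1$. The total rate is at most $N^C\theta^{-2}$, and $|\Psi|\le N^C$. This proves the second bound. Now let $(t,Z)$ be good.

\medskip\noindent\emph{Step 1: Decomposition.} If $|y_e|\le r$ and $|w_e|\le2r$, then $|\nabla_eL_e|=|\psi(z_i)-\psi(z_j)|\le Cr$. For $|w_e|<r$ we have $Y_e=0$, and Lemma \ref{Lemma:scat} ii) gives
\[ u_e\le C\lambda|w_e|\,r^2\min\{|w_e|^2,\theta^2|w_e|^{-2}\}\le\frac CN\,\frac{r^2}{(|w_e|^2+\theta)^{1/2}} . \]
For $|w_e|\ge r$ we apply Lemma \ref{Lemma:scat} iii) to the bracket in \eqref{ue}, as a function of $Z'$. Its $C^2$ and $C^4$ norms on the cap are at most $N^C\theta^{-1/2}$ and $N^C\theta^{-3/2}$. Thus
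\[ u_e=\frac\nu N\Bigl[\frac14\Gamma_e(L_e)+\cL_eY_e+\Gamma_e(Y_e)\Bigr]+O(N^C\sqrt\theta). \]
Write $\Xi_e=\Xi_i+\Xi_j$ and note that $\cL_eG/G=\cL_eL_e+\Gamma_e(L_e)$. The square bracket equals
\[ \frac\zeta2\,\frac{\cL_eG}G+\frac{(1-\zeta)^2}4\Gamma_e(L_e)+\one_{|w_e|\ge1}\bigl[-\cL_e\Xi_e-\Gamma_e(L_e,\Xi_e)+\Gamma_e(\Xi_e)\bigr]. \]
For $|y_e|\le r$, the second term is at most $Cr^2|w_e|^{-1}\one_{|w_e|\le2r}$. If $\alpha_0$ is large enough, we conclude that
\begin{equation}\label{dec}
U\le\tfrac12U_1+U_2+C_*\sum_is_i+1,
\end{equation}
where $C_*$ does not depend on $K$, and
\begin{align*}
U_1&=\frac\nu N\sum_e\chi^N(y_e)\zeta(w_e)\frac{\cL_eG}G-\Psi,\\
U_2&=\frac\nu N\sum_{e:\,|w_e|\ge1}\chi^N(y_e)\bigl[-\cL_e\Xi_e-\Gamma_e(L_e,\Xi_e)+\Gamma_e(\Xi_e)\bigr],\\
s_i&=\frac{r^2}N\sum_{l\ne i}\frac{\chi^N(q_i-q_l)\,\one_{|p_i-p_l|\le2r}}{(|p_i-p_l|^2+\theta)^{1/2}} .
\end{align*}

\medskip\noindent\emph{Step 2: Slow pairs.} Let $e$ consist of the particles $i$ and $j$, with $|w_e|\ge1$. Near such a configuration $\Xi_i$ does not depend on $p_j$, so
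\[ \cL_e\Xi_i=a(p_i-p_j):\nabla^2_{p_i}\Xi_i+2(\operatorname{div}a)(p_i-p_j)\cdot\nabla_{p_i}\Xi_i . \]
The matrix $|w_e|a(w_e)$ is a projection of rank two, and $a$ and $\operatorname{div}a$ are bounded on $|w|\ge1$. Moreover, $|\nabla_{p_i}\Xi_i|\le CKr^2h(z_i)$. With \eqref{hardy} we get
\[ -\cL_e\Xi_i\le-\frac{K\jb{p_i}}{2|w_e|}\,s_i+CKr\,h(z_i). \]
Sum over the partners $j$. By Lemma \ref{Lemma:good} ii) and iii),
\[ \frac1N\sum_j\chi^N(q_i-q_j)\le C,\qquad \frac{\jb{p_i}}N\sum_{j:\,|p_i-p_j|\ge1}\frac{\chi^N(q_i-q_j)}{|p_i-p_j|}\ge c . \]
Consequently, with $c,C$ independent of $K$,
\[ U_2\le-cK\sum_is_i+C\sum_i\bigl(Kr\,h(z_i)+K^2r^4h(z_i)^2\bigr). \]
We fix $K=C_*/c$. Lemma \ref{Lemma:good} iv) then yields
\begin{equation}\label{U2}
U_2+C_*\sum_is_i\le CNr^4 .
\end{equation}

\medskip\noindent\emph{Step 3: Consistency.} Let $f_*=f(z_*)$, and let $\cL$ be the operator $\cL_e$ in the variables $(z,z_*)$. The kernel
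\[ B(z,z_*)=\nu\chi^N(y)\zeta(w)\frac{\cL(ff_*)}{ff_*}-k^N(y)\cdot\bigl(\psi(z)-\psi(z_*)\bigr) \]
is symmetric and vanishes on the diagonal. We have
\[ \Bigl|\frac{\cL(ff_*)}{ff_*}\Bigr|\le\frac C{|w|}+C\frac{|\psi(z)-\psi(z_*)|}{|w|^2}\le\frac C{|w|}+C\frac{|y|}{|w|^2}. \]
Together with \eqref{kN}, this gives $|B|\le Cm$. Also $|\nabla^jB|\le Cr^{-5-j}$ for $j\le n_0$.

For a finite signed measure $\eta$ write $B\eta=\int B(\cdot,z_*)\,\dd\eta(z_*)$. Integration by parts in $p_*$ gives
\[ Bf=\frac\nu f\,\nabla_p\cdot\int\chi^N(y)\zeta(w)a(w)\bigl(f_*\nabla_pf-f\nabla_{p_*}f_*\bigr)\,\dd z_*-(k^N*\rho_t)\cdot\psi, \]
and hence $\int(Bf)f=0$. Put $\varepsilon=Bf-\nu Q(f)/f+E\cdot\psi$. Then $\int\varepsilon f=0$ and $\varepsilon\in\cF$. Moreover, $\|\varepsilon\|_\infty\le Cr^2$. Indeed, $\|(1-\zeta)a\|_1\le Cr^2$, and convolution with the even kernel $\chi^N$ changes $E$, $a*_pf$ and the first two derivatives of the latter by $O(r^2)$. By \eqref{Psi} and the oddness of $k^N$,
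\begin{align*}
\frac{U_1}N&=\frac12\int B\mu\,\dd\mu-\int\Bigl[\nu\frac{Q(f)}f-E\cdot\psi\Bigr]\dd\mu\\
&=\frac12\int\varphi\,\dd(\mu-f)+\int\varepsilon\,\dd(\mu-f),\qquad\varphi:=B(\mu-f).
\end{align*}
By \eqref{ent2}, the last integral is at most $D+Cr^4\le CD$.

\medskip\noindent\emph{Step 4: The quadratic term.} We have $\varphi\in\cF$, and $\|\varphi\|_\infty\le C$ by Lemma \ref{Lemma:good} i) and \eqref{mb}. In view of \eqref{ent2}, it remains to show that $\int\varphi^2f\le CD$.

Let $\tilde\varphi=B(\varphi f)$. This function belongs to $\cF$ and is bounded by a constant. Schur's test and \eqref{mb} give $\int\tilde\varphi^2f\le C\int\varphi^2f$. Use the symmetry of $B$ and apply \eqref{ent2} to $s\tilde\varphi$, with $0<s\le1$:
\[ \int\varphi^2f=\int\tilde\varphi\,\dd(\mu-f)\le\frac Ds+Cs\int\varphi^2f . \]
For a small fixed $s$ the last term can be absorbed. Thus $U_1\le CND$, and the lemma follows from \eqref{dec} and \eqref{U2}.
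\end{proof}

\subsection{Stochastic result}
\begin{proof}[Proof of Proposition \ref{Prop:jump}]
Write $D_t=D(t,\bar Z(t))$. Lemmas \ref{Lemma:L2} and \ref{Lemma:D} give
\[ \bar\IE\bigl[\one_{\bar Z(0)\in\cB}\,e^{ND_t/2-I_t}\bigr]\le e^{Nr^4}. \]
Also $\bar\IP[\bar Z(0)\notin\cB]\le e^{-cN}$. Therefore, outside an event of probability $Te^{-5Nr^4}+e^{-cN}$,
\begin{equation}\label{event}
\bar Z(0)\in\cB\qquad\text{and}\qquad\int_0^Te^{ND_t/2-I_t}\,\dd t\le e^{6Nr^4}.
\end{equation}
Consider such a path. Call $t$ \emph{regular} if $ND_t\le2I_t+14Nr^4$. The other times form a set of measure at most $e^{-Nr^4}$. By the second bound of Lemma \ref{Lemma:U}, they contribute at most $1$ to $I_T$. As long as $I_t\le\frac14Nr^4\log N$, all regular times are good, and the first bound gives
\[ I_t\le1+C\int_0^t(I_s+Nr^4)\,\dd s . \]
Gronwall's lemma yields $I_t\le Ce^{CT}Nr^4$, which is strictly below $\frac14Nr^4\log N$ for large $N$. Since $I$ is continuous, this bound holds on all of $[0,T]$. Thus every regular time is good, and $D_t\le Cr^4$ there.

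Let $\|\varphi\|_\infty,\|\varphi\|_{Lip}\le1$, and let $\varphi_r$ be a mollification at scale $r$ with $\|\varphi-\varphi_r\|_\infty\le r$. Apply \eqref{ent2} to $r^2\varphi_r$. At regular times we find
\[ d_{BL}(\mu[\bar Z(t)],f_t)\le2r+Cr^2\le3r . \]

To reach all times, divide $[0,T]$ into intervals of length between $\theta^3/2$ and $\theta^3$. Each contains a regular time. The total rate is at most $N^C\theta^{-2}\le\theta^{-3}$. Hence, except with probability $2T\theta^{-3}/N!$, no interval contains more than $N$ jumps. By Lemma \ref{Lemma:scat} ii), the empirical measure then varies by at most $C\sqrt\theta$ on each interval, and so does $f_t$. This gives $d_T(\bar Z,f)\le4r$.

Finally, by Lemma \ref{Lemma:good} iii), each particle jumps at good times with a rate of at least $c\lambda N\ge c\theta^{-2}$. Divide $[0,T]$ into intervals of length between $r^2/4$ and $r^2/3$. On the event \eqref{event}, the rate of each particle, integrated over each interval, exceeds $N$. For a given particle and interval, the probability that this happens without a jump is at most $e^{-N}$. This is because the indicator of no jump, multiplied by the exponential of the integrated rate, is a martingale. So the path is gap-free, up to a further probability $4TNr^{-2}e^{-N}$. The exceptional probabilities add up to less than $e^{-4Nr^4}$.
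\end{proof}

\section{From the Jump Process to Newton's Equations}
Until the last subsection, $N$ and $T$ are fixed. Given $\bar Z(0)=Z_0$, a path of the jump process is determined by its \emph{history}
\[ \mathfrak h=(t_l,e_l,n_l)_{1\le l\le M},\qquad0<t_1<\dots<t_M<T, \]
which lists the times, pairs and impact vectors of the jumps. With respect to $\prod_l\dd t_l\,\dd n_l$ and counting measure in the discrete variables, the history has the density
\begin{equation}\label{dens}
\pi_0(\mathfrak h)=\exp\Bigl(-\pi\lambda\sum_e\int_0^T\chi^N(y_e)|w_e|\,\dd t\Bigr)\prod_l\lambda\,\chi^N(y_{e_l}(t_l))\,\bigl(w_{e_l}(t_l-)\cdot n_l\bigr)_- .
\end{equation}

\subsection{Absence of recollisions}
\begin{Lemma}\label{Lemma:rec}
Let $N$ be large. For almost every $Z_0$, almost every gap-free history has the following property. If
\begin{equation}\label{rec}
y_e(s)=\pm y_{e_l}(t_l)
\end{equation}
for a pair $e$, a time $s\in[0,T]$ and an index $l$, then $e=e_l$, $s=t_l$ and the sign is $+$.
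\end{Lemma}
\begin{proof}
Fix $M$, the pairs $e_1,\dots,e_M$ and gap-free times $t_1,\dots,t_M$. Describe the $j$-th jump as $w_{e_j}\mapsto O_jw_{e_j}$, with $O_j\in SO(3)$. By Lemma \ref{Lemma:scat} i), it suffices to prove the claim for almost every point of the manifold
\[ \mathcal M=\{(Z_0,O_1,\dots,O_M)\}. \]
We may assume that all relative momenta which are rotated are nonzero.

For fixed rotations, each jump is a linear isometry of the momentum space $\IR^{3N}$. So the state at any time is a diffeomorphic image of $Z_0$. By \eqref{kN}, the force of $H_0$ has Lipschitz constant $Cr^{-3}$ on $\IR^{3N}$. On time intervals of length at most $r^2$, it therefore enters the linearized dynamics with the small factor $r^{-3}(r^2)^2=r$.

Consider a nontrivial coincidence \eqref{rec}. Relabel the two pairs and times as $(e^-,t^-)$ and $(e^+,t^+)$, with $t^-\le t^+$. The coincidence says that
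\[ \Theta:=y_{e^+}(t^+)\mp y_{e^-}(t^-)=0 . \]
We claim that the differential of $\Theta$ on $\mathcal M$, at fixed $s$, has rank at least two.

Suppose first that a member of $e^+$ jumps during $[t^-,t^+)$, and let $t_j$ be the last such jump. Then $0<t^+-t_j\le r^2$, and $y_{e^-}(t^-)$ does not depend on $O_j$. Varying $O_j$ changes the outgoing $w_{e_j}$ by an arbitrary vector $v$ of a plane. It changes $w_{e^+}$ by $\kappa v$, with a fixed $\kappa\in\{\pm\frac12,\pm1\}$. The resulting variation of $\Theta$ is $(t^+-t_j)(\kappa v+O(r|v|))$, which has rank two.

Suppose next that there is no such jump, so that $t^+-t^-\le r^2$. If $y_{e^+}\mp y_{e^-}$ is not identically zero as a function of the positions, some $q_i$ occurs in it with a nonzero integer coefficient $\kappa$. The derivative of $\Theta$ with respect to $q_i(t^-)$ is then $\kappa\,\mathrm{Id}+O(r)$. Otherwise $e^+=e^-=(i,j)$, $t^-<t^+$ and $\Theta=\int_{t^-}^{t^+}w_{e^+}\,\dd t$. The derivative with respect to $p_i(t^-)$ is then $(t^+-t^-)(\mathrm{Id}+O(r))$. This proves the claim.

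Restrict $s$ to one of the closed intervals into which the jumps divide $[0,T]$. Then $\Theta$ extends smoothly to $\mathcal M\times\IR$. By the claim, the coincidences lie in countably many submanifolds of $\mathcal M\times\IR$ of codimension two. Their projections to $\mathcal M$ are null sets.
\end{proof}

\subsection{Comparison result}
\begin{proof}[Proof of Proposition \ref{Prop:comp}]
Fix $T$, an initial state $Z_0\in\cB$ and a history $\mathfrak h$. We construct a trial trajectory $Z^\ell$, which starts at $Z_0$ with the flow of $H_0$. At time $t_l$ we put an obstacle at
\[ x_l=y^\ell_{e_l}(t_l)-\ell n_l . \]
That is, we add $\theta\omega((y_{e_l}-x_l)/\ell)$ to the Hamiltonian until $y^\ell_{e_l}$ leaves the ball $B(x_l,\ell)$. Let $A_\ell$ be the set of histories with the following properties.
\begin{enumerate}[a)]
\item For each $l$, we have $w^\ell_{e_l}(t_l)\cdot n_l<0$, and the $l$-th passage ends before $t_{l+1}$, where $t_{M+1}=T$.
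\item Apart from these passages, no curve $y^\ell_e$ meets any of the closed balls $B(\pm x_l,\ell)$.
\item $\sup_{t\le T}d_{BL}(\mu[Z^\ell(t)],\mu[\bar Z(t)])\le r$, where $\bar Z$ is the jump path with history $\mathfrak h$.
\end{enumerate}

\noindent\emph{Step 1: The probability of a history.} Say that $\cP$ \emph{realizes} $\mathfrak h\in A_\ell$ if the points of $\cP\cup(-\cP)$ within distance $\ell$ of the curves $\pm y^\ell_e$ are exactly the $\pm x_l$. By b), $Z^\ell$ is then the true trajectory of \eqref{Ham}. The history can be read off from its entries into the obstacles, so $\cP$ realizes at most one history.

For the same reason, the map $(t_l,n_l)_l\mapsto(x_l)_l$ is injective on $A_\ell$. This map is triangular, with Jacobian $\prod_l\ell^2(w^\ell_{e_l}(t_l)\cdot n_l)_-$. We apply the Mecke formula for Poisson processes \cite[Thm.~4.4]{LastPenrose} and change variables. The two choices of sign for each point cancel the factor $\frac12$ in the intensity. The realized history thus has, on $A_\ell$, the density
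\[ \pi_\ell(\mathfrak h)=\exp\Bigl(-\frac\lambda{2\ell^2}\int_{S_\ell\cup(-S_\ell)}\chi^N\Bigr)\prod_l\lambda\,\chi^N(x_l)\,\bigl(w^\ell_{e_l}(t_l)\cdot n_l\bigr)_- , \]
where $S_\ell$ is the $\ell$-neighbourhood of the union of the curves $y^\ell_e$.

\medskip\noindent\emph{Step 2: The limit $\ell\to0$.} Let $\mathfrak h$ be a gap-free history with $\pi_0(\mathfrak h)>0$, which has no central impact and has the property of Lemma \ref{Lemma:rec}. Rescale space and time by $\ell$ during a passage. The relative motion converges to \eqref{scat}, and the other forces are negligible. Each passage therefore lasts a time $O(\ell)$. By induction over the jumps, the positions of $Z^\ell$ converge uniformly to those of $\bar Z$. The momenta stay bounded and converge uniformly, except for the two particles which are in a passage. Since $4/N<r$, properties a) and c) hold for small $\ell$.

By Lemma \ref{Lemma:rec} and compactness, b) could only fail for the pair $e_l$ and the ball $B(x_l,\ell)$, at times close to $t_l$. But before and after the passage, $w^\ell_{e_l}$ is bounded away from zero and its derivative is bounded. Hence $|y^\ell_{e_l}-x_l|^2$ is convex on both sides, on time intervals whose length does not depend on $\ell$. This excludes a second visit. So $\mathfrak h\in A_\ell$ for small $\ell$.

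The $\ell$-neighbourhood of a curve of length $s$ has volume at most $\pi\ell^2s+\frac43\pi\ell^3$. Cut the curves into short arcs and use the continuity of $\chi^N$. This gives
\[ \limsup_{\ell\to0}\frac1{2\ell^2}\int_{S_\ell\cup(-S_\ell)}\chi^N\le\pi\sum_e\int_0^T\chi^N(y_e)|w_e|\,\dd t . \]
Comparing with \eqref{dens}, we obtain $\liminf_{\ell\to0}\one_{A_\ell}\pi_\ell(\mathfrak h)\ge\pi_0(\mathfrak h)$.

\medskip\noindent\emph{Step 3: Choice of $\ell$.} By dominated convergence,
\[ \int_\cB\dd Z_0\int_{\text{gap-free}}\bigl(\pi_0-\one_{A_\ell}\pi_\ell\bigr)_+\,\dd\mathfrak h\longrightarrow0\qquad(\ell\to0). \]
Take $\ell$ so small that this is at most $e^{-N^2-N}$ for each of the finitely many values of $T$. If $\cP$ realizes a history with $d_T(\bar Z,f)\le4r$, then $d_T(Z,f)\le5r$ by c). Integrating against the initial density proves the first assertion.

The expected number of quadruples of points of $\cP$ which lie in a common ball of radius $\ell$ is $O(\ell^{-8}\ell^9)$, at fixed $N$. If there is no such quadruple, then $\|W_N\|_\infty\le6N\theta$. This proves the second assertion.
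\end{proof}

\subsection{Typicality}
\begin{proof}[Proof of Theorem \ref{Thm}]
Take $\alpha\ge\max\{\alpha_0,\gamma+2\}$, choose $\ell_N$ by Proposition \ref{Prop:comp}, and sample $W_N$ according to \eqref{W}. By the Borel-Cantelli lemma, almost surely $\|W_N\|_\infty\le N^{-\gamma}$ for all large $N$.

Fix rational numbers $0<T<T'$ and an integer $R$. Let $\cC$ be the class of solutions satisfying Assumption \ref{Ass} with $T^*>T'$ and $c_0^{-1},C_0,\dots,C_{n_0+4}\le R$ on $[0,T']$. There are countably many such classes, so it suffices to treat one of them. For $f\in\cC$ let
\[ P_N(f)=f_0^{\otimes N}\bigl[d_T(Z,f)>5r\bigr], \]
which is a function of $W_N$. Apply Proposition \ref{Prop:jump} on $[0,T']$, and Proposition \ref{Prop:comp} with a multiple of $1/N$ between $T$ and $T'$. For large $N$, uniformly in $f\in\cC$, we get
\begin{equation}\label{ann}
\IE\,P_N(f)\le2e^{-4Nr^4}.
\end{equation}

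By the covering theorem there is a subset $\cC_N\subset\cC$, with
\[ \log\#\cC_N\le Cr^{-3-30/n_0}\le Nr^4, \]
such that for each $f\in\cC$ some $\tilde f\in\cC_N$ satisfies $|\log f_0-\log\tilde f_0|\le r^4$ on $\{|p|\le1/r\}$. By \eqref{ann} and Markov's inequality,
\[ \IP\Bigl[\max_{\tilde f\in\cC_N}P_N(\tilde f)>e^{-2Nr^4}\Bigr]\le2e^{-Nr^4}. \]
This is summable. Hence, almost surely, $P_N\le e^{-2Nr^4}$ on $\cC_N$ for all large $N$.

Let $f$ and $\tilde f$ be as above. We have $f_0^{\otimes N}\le e^{Nr^4}\tilde f_0^{\otimes N}$ wherever $\max_i|p_i|\le1/r$. For every realization of $W_N$, therefore,
\begin{equation}\label{last}
f_0^{\otimes N}\bigl[d_T(Z,\tilde f)>5r\bigr]\le e^{Nr^4}P_N(\tilde f)+CNe^{-c/r}.
\end{equation}
Average \eqref{last} over $W_N$ and use \eqref{ann} for both solutions. We find that $d_T(Z,f)\le5r$ and $d_T(Z,\tilde f)\le5r$ hold simultaneously with positive probability. Consequently,
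\[ \sup_{t\le T}d_{BL}(f_t,\tilde f_t)\le10r. \]
Inserting this in \eqref{last} shows that, almost surely, for all large $N$ and all $f\in\cC$,
\[ f_0^{\otimes N}\bigl[d_T(Z,f)>15r\bigr]\le e^{-Nr^4}+CNe^{-c/r}\le e^{-c'N^\delta}. \]
Fix one realization for which this holds for every class. Replace by zero the finitely many $W_N$ which are undefined or violate $\|W_N\|_\infty\le N^{-\gamma}$. This proves the theorem.
\end{proof}

\end{document}
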